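\documentclass[preprint,pra,amsmath]{revtex4}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\begin{document}

\title{Finite Multiplicity of Threshold Bound States in Many--Particle Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For short--range potentials it is shown that every eigenvalue of the $N$--particle Schr\"odinger operator, embedded threshold eigenvalues included, has finite multiplicity. The proof needs no spectral assumptions on subsystems and covers all $N$ in dimensions $d=2$ and $d\geq4$, and $N\leq4$ in dimension $d=3$.
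\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

The subject of this paper is the Hamiltonian
\begin{equation}\label{ham}
H=H_0+\sum_{1\leq i<j\leq N}V_{ij}(r_i-r_j),\qquad r_i\in\mathbb R^d,
\end{equation}
of $N$ particles with arbitrary masses and real short--range potentials, where $H_0$ is the kinetic energy in the center of mass frame. Its thresholds are zero and the eigenvalues of the Hamiltonians obtained by breaking the system into non-interacting clusters. Under standard assumptions, eigenvalues away from thresholds have finite multiplicity \cite{mourre,pss} and exponentially decaying eigenfunctions \cite{fh}, and they can accumulate at a threshold only from below \cite{perry}. These theorems say nothing about an eigenvalue that coincides with a threshold. We ask whether its multiplicity is finite as well.

For two particles the answer is classical \cite{jk}. The closest earlier work is that of Skibsted and Wang \cite{sw}. They show that bound and resonance states form a finite--dimensional space at every negative \emph{two--cluster} threshold, Coulomb forces being allowed. Their method is a reduction to a one--body problem, and it excludes already the zero threshold of three particles. Zero energy states at the bottom of the spectrum are analyzed in \cite{bbv} when the subsystems have no virtual levels. We know of no general result for thresholds with three or more clusters. There the Efimov effect \cite{efimov} or its planar analogue \cite{nms} can occur in the system and in its subsystems, so that the threshold may be a limit point of other thresholds.

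Here we prove that all eigenvalues of (\ref{ham}) have finite multiplicity in two cases: for any $N$ if $d=2$ or $d\geq4$ and $V_{ij}=o(|r|^{-2})$ (Theorem~\ref{th:2}), and for $N\leq4$ if $d=3$ and $V_{ij}=O(|r|^{-2-\epsilon})$ (Theorem~\ref{th:3}). Nothing is assumed about bound states or resonances of subsystems. Many--body forces are allowed, and the conclusion holds a fortiori for any statistics. For $d=3$ and $N\geq5$ our result is only conditional: pairs and triples remain arbitrary, but larger subsystems must have no virtual level at the given energy. We do not treat $d=1$ or Coulomb tails.

Infinite multiplicity would mean that there are eigenfunctions living at arbitrarily large distances. Seen from such distances the interactions have zero range, and the virial identity holds up to a defect, the scale anomaly. The main point of the proof is that this anomaly is never negative. For zero--range bosons such a sign is familiar in physics from the three--body contact \cite{contact}. Here it is derived for all subsystems by induction, and it leads to logarithmic convexity in the sense of Agmon and Nirenberg \cite{an}. We also use convex functions of Graf--Yafaev type \cite{graf,yafaev}, convergence in varying Hilbert spaces \cite{ks}, and the idea of non-exceptional weights from elliptic theory on cones \cite{lm}.

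In Sec.~\ref{sec:2} we construct the scaling limits and prove the induction step for a general system. Sec.~\ref{sec:3} closes the induction for $d=2$ and $d\geq4$, and Sec.~\ref{sec:4} deals with $d=3$.

\section{Scaling Limits and Multiplicity at Threshold}\label{sec:2}

We use the geometric form of the problem \cite{dg}. Let $X$ be a Euclidean space and $\{X_a\}$ a finite family of subspaces, closed under intersections and containing $X_{a_{\min}}=X$ and $X_{a_{\max}}=\{0\}$. Put $X^a=X_a^\perp$, $d_a=\dim X_a$, and split $x=x_a+x^a$, $\nabla=\nabla_a+\nabla^a$. We write $a\leq b$ if $X_b\subset X_a$, and $X_{a\vee b}=X_a\cap X_b$. An index $a\neq a_{\max}$ is called proper, and for it we set
\[
\rho_a(x)=\min_{b\not\leq a}|x^b|,\qquad X_a'=\{x\in X_a|\ \rho_a(x)>0\}.
\]
The Hamiltonian and its subsystems are
\[
H=-\Delta+\sum_aV_a(x^a),\qquad H^a=-\Delta^a+\sum_{b\leq a}V_b(x^b)\quad\text{in }L^2(X^a),
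\]
with $V_{a_{\min}}=0$. Each $H^a$ is an operator of the same type, and objects belonging to it carry the superscript $a$. For (\ref{ham}) the index $a$ runs over cluster decompositions, and all $d_a$ are multiples of $d$. The requirements on the potentials are these.
\begin{itemize}
\item[R1] $V_a$ is real and relatively compact with respect to the Laplacian in $L^2(X^a)$.
\item[R2] $V_a(y)=o(|y|^{-2})$ as $|y|\to\infty$.
\end{itemize}

Fix $\tau\in\mathbb R$ and put $L=H-\tau$, $L^a=H^a-\tau$. Let $B_R$ be the ball of radius $R$, and $\|u\|_R$ the $L^2$ norm over $R\leq|x|\leq2R$. By $\cE\subset H^2_{loc}$ we denote the completion of the compactly supported $H^2$ functions in the norm $\|\langle x\rangle^{-1}u\|+\|\langle x\rangle Lu\|$. The \textbf{order} of a solution $w\in\cE$ of $Lw=0$ is the supremum of all $\sigma$ with $\|w\|_R=O(R^{1-\sigma})$. Let $\cZ$ be the space of solutions of positive order and $\cW$ the space of those of order $\geq1$. Cutting off an $L^2$ eigenfunction shows that it lies in $\cE$, so
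\[
\ker(H-\tau)\subset\cW\subset\cZ .
\]
We say that $H$ has a \textbf{virtual level} at $\tau$ if $\cZ\neq\cW$.

We need a variant of Yafaev's function \cite{yafaev}. For proper $a$ let $\nu_a$ be independent random variables with smooth densities supported in $[K^{-d_a},2K^{-d_a}]$, where $K\geq4$. For $0<\delta\leq1$ put
\[
g_\delta(x)=\mathbb E\max_a\,(1+\delta^2\nu_a)|x_a|^2 .
\]
Suppose the maximum is attained at $b$. Comparison with $a_{\min}$ gives $|x^b|^2\leq2\delta^2K^{-d_b}|x|^2$. For $a\not\leq b$, comparison with $a\vee b$ gives $|x^{a\vee b}|^2\geq\frac13\delta^2K^{1-d_b}|x|^2$. Since $|x^{a\vee b}|\leq C(|x^a|+|x^b|)$, for a large fixed $K$ we get
\begin{equation}\label{cell}
|x^b|\leq C\delta|x|,\qquad\rho_b(x)\geq c\delta|x| .
\end{equation}
The function $g_\delta$ is convex and homogeneous of degree two, $|x|^2\leq g_\delta\leq2|x|^2$, and $\nabla g_\delta=2\mathbb E(1+\delta^2\nu_b)x_b$. By (\ref{cell}), with $\Pi_a$ the projection onto $X_a$,
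\begin{equation}\label{hess}
\nabla g_\delta\in X_a\ \text{ if }|x^a|<c\delta|x|,\qquad g_\delta''\geq2\Pi_a\ \text{ if }\rho_a>C\delta|x| .
\end{equation}
Write $g_\delta=|x|^2+\delta^2\mathbb E\max_a(\nu_a|x_a|^2-|x^a/\delta|^2)$ and change variables in the expectation. This shows that $g_\delta$ is smooth for $x\neq0$, with $|\partial^\alpha g_\delta|\leq C_\alpha(\delta|x|)^{2-|\alpha|}$ for $|\alpha|\geq2$. Outside $T_\delta=\bigcup_a\{c\delta\leq|x^a|/|x|\leq C\delta\}$ the index $b$ is determined by (\ref{cell}), so $g_\delta$ is locally quadratic there.

\begin{lemma}\label{lem:1}
Put $I_R(u)=\int_{|x|\geq R/2}(|x|^{-2}|u|^2+|x|^2|Lu|^2)$. There is a constant $C$ such that for any $\kappa,\delta\in(0,1]$, all $R\geq R_0(\kappa,\delta)$, all proper $a$ and all $u\in\cE$
\begin{gather}
\int_{|x|\geq R,\ \rho_a\geq\kappa|x|}|x|^{-2}\rho_a^2|\nabla_au|^2\leq CI_R(u),\label{good}\\
\int_{|x|\geq R}|x|^{-2}|\nabla g_\delta\cdot\nabla u|^2\leq CI_R(u).\label{rad}
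\end{gather}
\end{lemma}

\begin{proof}
We may assume that $u$ has compact support. Let $G=R^2\phi(g_\delta/R^2)$, where $\phi$ is smooth and convex, $\phi=0$ below $3/4$ and $\phi'=1$ above $1$. Then
\[
\re\langle Lu,\nabla G\cdot\nabla u+\tfrac12(\Delta G)u\rangle=\int G''(\nabla\bar u,\nabla u)-\frac14\int(\Delta^2G)|u|^2+\frac12\sum_a\int V_a\operatorname{div}(|u|^2\nabla G).
\]
Here $|\Delta G|\leq C$ and $|\Delta^2G|\leq C|x|^{-2}(1+\delta^{-2}1_{T_\delta})$. From $g_\delta''x=\nabla g_\delta$ and the Cauchy--Schwarz inequality, $|\nabla G\cdot\nabla u|^2\leq4|x|^2G''(\nabla\bar u,\nabla u)$.

In the term with $V_a$ insert $1=\zeta+(1-\zeta)$, where $\zeta$ is a conic cutoff to $|x^a|<c\delta|x|$. On its support $\nabla G\in X_a$, so the part with $\zeta$ can be integrated by parts in $x_a$ without differentiating $V_a$. What remains is supported in $|x^a|\geq c\delta|x|/2$. By R2 it is at most $\int_{|x|\geq R/2}|x|^{-2}|u|(|u|+|\nabla G\cdot\nabla u|)$ for large $R$, uniformly in $\delta\in[\delta_0,1]$. Hence
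\[
\int_{|x|\geq R}g_\delta''(\nabla\bar u,\nabla u)\leq CI_R(u)+C\delta^{-2}\int_{T_\delta,\ |x|\geq R/2}|x|^{-2}|u|^2 .
\]
Multiply by $\delta$ and integrate over $[\delta_0,1]$, where $\delta_0$ is a small multiple of $\kappa$. Because $\int\delta^{-1}1_{T_\delta}(x)\,d\delta\leq C$, the second relation in (\ref{hess}) gives (\ref{good}).

Now let $|x^b|\leq C\rho_b$. Choose $a\not\leq b$ with $|x^a|=\rho_b$ and put $b'=a\vee b$. The vector $x_b-x_{b'}$ lies in $X_b$ and has length at most $|x^{b'}|\leq C\rho_b$. If $b'$ is proper, then $\rho_{b'}\geq\rho_b$ and the step can be repeated. Thus $|x_b\cdot\nabla u|\leq C\sum_{b'\geq b}\rho_{b'}|\nabla_{b'}u|$. Together with (\ref{cell}), and (\ref{good}) for $\kappa=c\delta$, this proves (\ref{rad}).
\end{proof}

Let $(S_Ru)(x)=R^{\dim X/2}u(Rx)$ and $L_R=R^2S_RLS_R^{-1}$. For a sequence of scales $R_n\to\infty$ we write $S_n$, $L_n$. A sequence $u_n\in H^2(X)$ is a \textbf{quasimode} if the supports lie in a common ball and $\|u_n\|+\|L_nu_n\|$ is bounded. It is \textbf{outer} if the supports also avoid a common neighborhood of the origin.

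A smooth real function $\chi$ is \textbf{adapted} if $\nabla\chi\in X_a$ in a neighborhood of $X_a$, for every $a$. Functions of $g_\delta$ that are constant near the origin are examples. For adapted $\chi\in C_0^\infty$ the norm of $\nabla\chi\cdot\nabla u$ is controlled by (\ref{good}), so multiplication by $\chi$ preserves quasimodes.

The induction involves four properties. The first one is
\begin{itemize}
\item[P1] $\dim\cW<\infty$. If $w_n\in\cW$ and $\|w_n\|_{L^2(B_{R_n})}\leq1$, then $S_nw_n\to0$ in $L^2_{loc}(X\setminus0)$, and $\|L_n\chi S_nw_n\|\to0$ for every adapted $\chi\in C_0^\infty$.
\end{itemize}
Suppose $H^a$ has this property and put $k_a=\dim\cW^a$. (For $a=a_{\min}$ we have $k_a=1$ if $\tau=0$ and $k_a=0$ otherwise.) Fix a basis of $\cW^a$, orthonormal if $\cW^a\subset L^2$. Restricting it to $B_R$, orthonormalizing and applying $S_R$ we get, for large $R$, an isometry $J_{a,R}\colon\mathbb C^{k_a}\to L^2(X^a)$. Define
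\[
\cK=\bigoplus_aL^2(X_a;\mathbb C^{k_a}),\qquad J_Ru=\sum_a(J_{a,R}\otimes1)u^{(a)}\in L^2(X).
\]
As long as P1 is known only for proper subsystems, we omit the summand $a_{\max}$ and consider only outer quasimodes.

By P1 the range of $J_{a,R}$ concentrates at $x^a=0$. Hence, as $R\to\infty$, $J_R$ preserves scalar products and commutes with bounded continuous functions. A bounded sequence $u_n\in L^2(X)$ converges \textbf{weakly} to $u\in\cK$ if $J_{R_n}^*u_n\to u$ weakly, and \textbf{strongly} if $\|u_n-J_{R_n}u\|\to0$. Convergence on annuli means strong convergence after multiplication by any function in $C_0^\infty(X\setminus0)$. Let $\cD$ be the space of strong limits of quasimodes. It depends on the sequence $R_n$.

Let $\cS$ be the direct sum, over proper $a$, of the $\mathbb C^{k_a}$--valued $L^2$ spaces on the unit spheres of $X_a$. Its scalar product is $(\cdot,\cdot)$ and its norm $|\cdot|$. With $t=\log|x|$ we represent $u$ and $f=-\Delta u$ by the $\cS$--valued functions
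\[
U(t)=\bigl(e^{(d_a/2-1)t}u^{(a)}(e^t\cdot)\bigr)_a,\qquad F(t)=\bigl(e^{(d_a/2+1)t}f^{(a)}(e^t\cdot)\bigr)_a .
\]
Apart from the summand $a_{\max}$, we have $\|u\|^2=\int e^{2t}|U|^2dt$, $\|f\|^2=\int e^{-2t}|F|^2dt$ and $\langle f,u'\rangle=\int(F,U')dt$. The derivative $\dot U$ represents $(\sD-1)u$, where $\sD=x\cdot\nabla+d_a/2$ on $X_a$. We identify $u$ with $U$.

\begin{lemma}\label{lem:2}
Let $u\in\cD$ be the limit of a quasimode $u_n$.

(a) $L_nu_n$ converges weakly to a vector $\sH u$ with $(\sH u)^{(a)}=-\Delta u^{(a)}$ on $X_a'$ and $(\sH u)^{(a_{\max})}=0$. The operator $\sH$ is symmetric on $\cD$.

(b) $\int_t^\infty|\dot U|^2\leq C\int_{t-1}^\infty|U|^2+C_u$. In particular $\sD u\in\cK$.

(c) $\cD$ is invariant under multiplication by adapted functions, and by smooth radial functions that are constant near the origin.
\end{lemma}

\begin{proof}
Test $L_nu_n$ against $\theta(x_a)\chi^a(x^a)J_{a,R_n}\beta$. Here $\beta\in\mathbb C^{k_a}$, $\theta\in C_0^\infty(X_a')$, and $\chi^a$ is an adapted cutoff of $H^a$ with small support, equal to one near zero. (For $a_{\max}$ take $\theta=1$.) By P1 and R2 this sequence and its image under $L_n$ converge strongly to $\theta\beta$ and $-\Delta\theta\,\beta$. This identifies all weak limit points and proves (a), the symmetry being inherited from $L_n$.

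Let $Z$ be a smooth vector field with $Z\in X_a$ near each $X_a$. If $Z\cdot\nabla u_n$ is bounded, it converges weakly to the distributional derivative $Z\cdot\nabla u$. Indeed, the test function $\theta\otimes J_{a,R_n}\beta$ can be restricted to a thin neighborhood of $X_a$, where one integrates by parts in $x_a$ only. Apply this to $Z=\nabla g_\delta$ away from the origin, use (\ref{rad}), and let $\delta\to0$. Since $\nabla g_\delta\to2x$ and $u^{(a)}\in H^2_{loc}(X_a')$, Fatou's lemma gives (b).

For adapted functions (c) is clear. If $\phi$ is constant near zero, (\ref{rad}) shows that $\limsup_n\|L_n\phi(g_\delta)u_n\|$ is bounded uniformly in $\delta$. So for $\delta_n\to0$ slowly enough $\phi(g_{\delta_n})u_n$ is a quasimode, and its limit is $\phi(|x|^2)u$.
\end{proof}

The \textbf{anomaly} of $u\in\cD$ is the quadratic form
\[
\cA(u)=\re\langle\sH u,(\sD-1)u\rangle=\re\int(F,\dot U)\,dt ,
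\]
and $u$ is called \textbf{null} if $\cA(u)=0$. The remaining properties are
\begin{itemize}
\item[P2] Every quasimode has a strongly convergent subsequence.
\item[P3] $\cA\geq0$ on $\cD$.
\item[P4] $\langle\sH u,u'\rangle=\langle u,\sH u'\rangle$ for null $u,u'$, even if they arise from different sequences of scales.
\end{itemize}
We call $H$ \textbf{tame} if it and all its subsystems have P1--4. The system with $X=\{0\}$ is trivially tame. The last requirement of this section concerns virtual levels and is void if there are none.
\begin{itemize}
\item[R3] $\cZ$ is spanned by $\cW$ and finitely many $w_j$. As $R\to\infty$, the functions $R^{\sigma_j-1}S_Rw_j$ converge on annuli to linearly independent $p_j=e^{-\sigma_jt}\Phi_j$, where $0<\sigma_j<1$ and $\Phi_j\in\cS$.
\end{itemize}

\begin{theorem}\label{th:1}
Let $H$ satisfy R1--2 and let its proper subsystems be tame. Then

(a) $H$ has the properties P1--2, and in particular $\dim\ker(H-\tau)<\infty$;

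(b) if R3 holds as well, $H$ is tame.
\end{theorem}

The proof rests on four lemmas, in which the proper subsystems are assumed tame.

\begin{lemma}\label{lem:3}
P2--4 hold for outer quasimodes and their limits. Each point of $X_a'$ has an adapted cutoff $\chi$, equal to one near that point, such that for a null outer $u$ the Fourier coefficients of $\chi u$ in $x_a$ are null for $H^a$.
\end{lemma}

\begin{proof}
The products $\theta(x_a)\chi^a(x^a)$ used above are adapted. From them we build a finite adapted partition $\sum_j\chi_j^2=1$ near the common support, where the support of each $\chi_j$ lies in some region $\{\rho_a>0\}$. One $\chi_j$ can be taken equal to one near a given point. We claim that
\begin{equation}\label{ims}
\cA(u)=\sum_j\cA(\chi_ju).
\end{equation}
On each $X_a$ the right side minus the left side is
\[
\sum_j\re\int\Bigl[|\nabla\chi_j|^2\,\bar u(\sD-1)u-(x\cdot\nabla\chi_j)\,\bar u\,(2\nabla\chi_j\cdot\nabla+\Delta\chi_j)u\Bigr].
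\]
Since $\sD u$ and $\nabla\chi_j\cdot\nabla u$ are in $L^2$, we may integrate by parts. The two terms become $\mp\int(1+\frac12x\cdot\nabla)(|\nabla\chi_j|^2)\,|u|^2$ and cancel. The difference of the two sides in P4 splits over $j$ in the same way, because $\sum_j\chi_j\sH\chi_j=\sH+\sum_j|\nabla\chi_j|^2$.

It remains to treat $u_n$ supported in a compact subset of $\{\rho_a>0\}$. There $L_n=L_n^a-\Delta_a+o(1)$ by R2, and $\nabla_au_n$ is bounded by (\ref{good}). Expand $u_n$ in a Fourier series in $x_a$ on a large cube. Each coefficient $\hat u_n(k)$ is a quasimode of $H^a$, and the tail of the series is small uniformly in $n$. So P2 for $H^a$ gives P2. In the limit $\hat u(k)\in\cD^a$, and $\sH u$ has the coefficients $(\sH^a+k^2)\hat u(k)$.

Split $\sD=\sD^a+\sD_a$. The identity $\re\langle(L_n^a-\Delta_a)u_n,\sD_au_n\rangle=\|\nabla_au_n\|^2$ passes to the limit if $u_n$ is first mollified in $x_a$. Removing the mollifier we obtain $\re\langle\sH u,\sD_au\rangle=\sum_kk^2\|\hat u(k)\|^2$. Since $\sD^a$ is skew--symmetric,
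\[
\cA(u)=\sum_k\cA^a(\hat u(k)) .
\]
This and (\ref{ims}) prove P3 and the last assertion. Then P4 follows from P4 for $H^a$, applied to each coefficient.
\end{proof}

Call $u_n\in S_n\cE$ a \textbf{blow--down sequence} if for every $r>0$
\[
\limsup_n\int_{|x|\geq r}|x|^{-2}|u_n|^2<\infty,\qquad\int_{|x|\geq r}|x|^2|L_nu_n|^2\to0 .
\]
By Lemmas~\ref{lem:1} and \ref{lem:3} a subsequence converges on annuli. The limit has $F=0$, and $U,\dot U\in L^2(0,\infty)$ by the proof of Lemma~\ref{lem:2}(b). For such a limit, or for $u\in\cD$, define $h=|U|^2$ and the distributions
\begin{equation}\label{Q}
Q=2|\dot U|^2-\tfrac12\ddot h-\re(F,U),\qquad\mu=\dot Q+2\re(F,\dot U).
\end{equation}
For $\sigma>0$ let $E_\sigma\subset\cS$ be spanned by all $\Phi$ such that $e^{-\sigma t}\Phi$ is the limit of a blow--down sequence, for some sequence of scales. We call $\sigma$ \textbf{critical} if $E_\sigma\neq0$.

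\begin{lemma}\label{lem:4}
(a) $\mu$ is a non-negative measure, and $2\cA(\phi u)=\int\phi^2d\mu$ for real $\phi(t)\in C_0^\infty(\mathbb R)$.

(b) For a non-zero limit of a blow--down sequence $\log h$ is convex. If $\|u\|_r\leq Cr^{1-\sigma}$ for all $r>0$, then $U=e^{-\sigma t}\Phi$ and $\mu=0$.

(c) The spaces $E_\sigma$ are mutually orthogonal. Hence at most countably many $\sigma$ are critical.
\end{lemma}

\begin{proof}
The vector $\sH(\phi u)$ is represented by $\phi F-2\dot\phi\dot U-\ddot\phi U$. With $\psi=\phi^2$, integration by parts gives
\[
\cA(\phi u)=\int\Bigl[\psi\re(F,\dot U)+\tfrac12\dot\psi\re(F,U)-\dot\psi|\dot U|^2+\tfrac14\dddot\psi h\Bigr]dt .
\]
This is the identity in (a), and the sign of $\mu$ follows from Lemma~\ref{lem:3}.

In (b) we have $F=0$, so $Q$ is non-decreasing. If $Q$ were positive somewhere, it would stay above a positive constant from there on. Testing (\ref{Q}) against translates of a fixed bump function shows that this contradicts $U,\dot U\in L^2(0,\infty)$. Thus $Q\leq0$ and $\ddot h\geq4|\dot U|^2$. Since $\dot h^2\leq4h|\dot U|^2$, the function $\log(h+\varepsilon)$ is convex for every $\varepsilon>0$, and so is $\log h$. Under the additional bound $\log h+2\sigma t$ is convex and bounded above on $\mathbb R$, hence constant. Then all the above inequalities are equalities, which gives $Q=0$ and $\dot U=-\sigma U$.

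For (c) take two limits $e^{-\sigma t}\Phi$ and $e^{-\sigma't}\Phi'$. Multiply them by $\phi\geq0$ and $\phi'$, where $\phi'=1$ on the support of $\phi$. Both products are null, and P4 gives $(\sigma^2-\sigma'^2)(\Phi,\Phi')\int\phi\,e^{-(\sigma+\sigma')t}dt=0$. Finally, $\cS$ is separable.
\end{proof}

\begin{lemma}\label{lem:5}
Put $N_\sigma(u,\rho)=\sup_{R\geq\rho}R^{\sigma-1}\|u\|_R$. If $\sigma>0$ is not critical, there is $M$ such that for all $\rho\geq M$ and all $u\in\cE$ with $N_\sigma(u,\rho)<\infty$
\begin{equation}\label{barrier}
N_\sigma(u,\rho)\leq MN_{\sigma+2}(Lu,\rho)+M\rho^{\sigma-1}\|u\|_{L^2(B_{M\rho})}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $u_n,\rho_n$ violate (\ref{barrier}) with $M=n$, and normalize $N_\sigma(u_n,\rho_n)=1$. Choose $R_n\geq\rho_n$ with $R_n^{\sigma-1}\|u_n\|_{R_n}\geq1/2$. The smallness of the last term in (\ref{barrier}) forces $R_n/\rho_n\to\infty$. Therefore $R_n^{\sigma-1}S_nu_n$ is a blow--down sequence. A limit of it is non-zero, because the convergence on annuli is strong, and satisfies $\|u\|_r\leq Cr^{1-\sigma}$. By Lemma~\ref{lem:4}(b), $\sigma$ is critical.
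\end{proof}

The next lemma uses the device of P\'olya peaks \cite{edrei}.

\begin{lemma}\label{lem:6}
Let $w\in\cZ$ have finite order $\sigma$, and put $m(R)=R^{\sigma-1}\|w\|_R$. There are $R_n\to\infty$ with $m(R_n)\geq R_n^{-o(1)}$ such that $S_nw/\|w\|_{R_n}$ converges on annuli to $e^{-\sigma t}\Phi$ with $0\neq\Phi\in E_\sigma$. In particular $\sigma$ is critical. If $m$ is unbounded, one can arrange that $m(R_n)\to\infty$.
\end{lemma}

\begin{proof}
For $\varepsilon=1/n$ the function $R^\varepsilon m$ is unbounded, while $R^{-\varepsilon}m\to0$. Choose $R'\geq n$ at which $R^\varepsilon m$ exceeds one and attains its maximum over $[1,R']$. Let $R_n$ maximize $R^{-\varepsilon}m$ over $[R',\infty)$. Then $m(R_n)\geq m(R')\geq R_n^{-\varepsilon}$, and
\[
m(R)\leq m(R_n)\max(R/R_n,R_n/R)^\varepsilon\qquad(R\geq1).
\]
Now pass to a subsequence and apply Lemma~\ref{lem:4}(b). If $m$ is unbounded, choose $R'$ so that $m$ itself attains there its maximum over $[1,R']$ and exceeds $n$.
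\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
(a) Let $\sigma\in(0,1)$ be non-critical. By Lemma~\ref{lem:4}(c) such numbers are dense. Put
\[
\|u\|_{(\sigma)}=\sup_{R\geq1}R^{\sigma-1}\|u\|_{L^2(B_R)},\qquad\|f\|_{[\sigma]}=\|f\|_{L^2(B_1)}+N_{\sigma+2}(f,1).
\]
The $u\in\cE$ with $\|u\|_{(\sigma)}+\|Lu\|_{[\sigma]}<\infty$ form a Banach space. On it (\ref{barrier}) gives $\|u\|_{(\sigma)}\leq C\|Lu\|_{[\sigma]}+C\|u\|_{L^2(B_{M^2})}$. The last seminorm is compact by R1 and Rellich's theorem. Hence the kernel $\cZ_\sigma$ of $L$ in this space has finite dimension, and
\[
\inf_{w\in\cZ_\sigma}\|u-w\|_{(\sigma)}\leq C\|Lu\|_{[\sigma]} .
\]
The spaces $\cZ_\sigma$ decrease to $\cW$ as $\sigma\uparrow1$. So $\dim\cW<\infty$, and $\cZ_\sigma=\cW$ for $\sigma$ close to one. For a quasimode $\|LS_n^{-1}u_n\|_{[\sigma]}\leq CR_n^{\sigma-1}$. Thus there are $w_n\in\cZ_\sigma$ with
\begin{equation}\label{split}
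\|u_n-S_nw_n\|_{L^2(B_r)}\leq C_\sigma r^{1-\sigma}\qquad(r\geq1/R_n).
\end{equation}

Let $w_n$ now be as in P1. From (\ref{barrier}) with $\rho=R_n/M$ we get $\|S_nw_n\|_r\leq C_\sigma r^{1-\sigma}$ for $r\geq1$ and every non-critical $\sigma<1$. So $S_nw_n$ is a blow--down sequence. For a non-zero limit the convex function $\log h$ would have slope at most $-2$ everywhere, contradicting $\int_{-\infty}^0e^{2t}h\,dt\leq1$. Hence $S_nw_n\to0$ on annuli. By dominated convergence $\int_{|x|\geq r}|x|^{-2}|S_nw_n|^2\to0$, and (\ref{good}) gives $\|L_n\chi S_nw_n\|\to0$. This proves P1.

By Lemma~\ref{lem:3} every quasimode has a subsequence that converges on annuli. Near the origin use (\ref{split}) with $\cZ_\sigma=\cW$. On $B_1$ we have $S_nw_n=J_{a_{\max},R_n}\beta_n$ with bounded $\beta_n$, and we may assume that $\beta_n$ converges. This proves P2.

(b) Let $\phi$ be a radial cutoff equal to one near the origin. By R3 we have $\|w_j\|_R=O(R^{1-\sigma_j})$, so no mass of $R^{\sigma_j-1}S_Rw_j$ collects at the origin. By Lemmas~\ref{lem:1} and \ref{lem:2}(c), $\phi p_j\in\cD$ for \emph{every} sequence of scales. By P1 the same is true of the vectors in the summand $a_{\max}$.

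These vectors do not contribute to the polarized anomaly
\[
2\cA(u,u')=\int\bigl[(F,\dot U')+(\dot U,F')\bigr]dt .
\]
For the summand $a_{\max}$ this is clear. For $U=\phi p_j$ the function $F$ has compact support in $t$, and $\dot U=(\dot\phi-\sigma_j\phi)p_j$ belongs to $\cD$ with image $\dot F$. By the symmetry of $\sH$ the second integral equals $\int(\dot F,U')dt$, which cancels the first.

Take $u\in\cD$ and apply (\ref{split}) with a non-critical $\sigma$ smaller than all $\sigma_j$, so that $\cZ_\sigma=\cZ$. By P1 and the linear independence of the $p_j$, the coefficients of $S_nw_n$ with respect to the $R_n^{\sigma_j-1}S_nw_j$ are bounded. Passing to a subsequence we find
\begin{equation}\label{dec}
u=\phi\sum_j\alpha_jp_j+u^{(a_{\max})}+v,\qquad\|v\|_{L^2(B_r)}\leq C_\sigma r^{1-\sigma}.
\end{equation}
This bound determines the $\alpha_j$, so $v$ does not depend on $\sigma$. Moreover $v\in\cD$ and $\cA(u)=\cA(v)$.

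Let $Y$ and $G$ represent $v$ and $\sH v$, and let $h,Q,\mu$ refer to $v$. Since $\sigma$ is arbitrarily small, (\ref{dec}) and Lemma~\ref{lem:2}(b) show that $h(t)$ and $\int_t^\infty|\dot Y|^2$ are $O(e^{\varepsilon|t|})$ as $t\to-\infty$, for every $\varepsilon>0$. As $e^{-t}G\in L^2$, it follows that $\int_{-\infty}^t|G|(|Y|+|\dot Y|)=O(e^{t/2})$. Integrating (\ref{Q}) over $\mathbb R$ we get
\begin{equation}\label{balance}
Q(-\infty)=2\cA(v)-\mu(\mathbb R)\in[-\infty,\infty).
\end{equation}

Suppose that either $Q(-\infty)<0$, or $Q(-\infty)=0$ and $\mu=0$. In the second case $Q(t)=O(e^{t/2})$. In both cases, near $-\infty$,
\begin{equation}\label{convex}
\tfrac12\ddot h\geq2|\dot Y|^2+\kappa-q,\qquad q\geq0,\qquad\int_{-\infty}^tq=O(e^{t/2}),
\end{equation}
with $\kappa>0$ in the first case and $\kappa=0$ in the second. Let $q_2$ be the second primitive of $2q$ that decays at $-\infty$. By (\ref{convex}) the function $\log(1+h)+q_2$ is convex. It grows sublinearly at $-\infty$, so it is bounded there. Then $h+q_2$ is bounded and convex, and its second derivative is integrable at $-\infty$. Hence $\kappa=0$ and $\dot Y\in L^2$.

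The first case is therefore impossible, and (\ref{balance}) gives P3. If $u$ is null, (\ref{balance}) puts us in the second case. Then $\mu=0$, $Y$ is bounded and $\dot Y\in L^2$.

It remains to prove P4. The first two terms in (\ref{dec}) belong to every $\cD$, so only the parts $v,v'$ of two null vectors need to be considered. Their radial cutoffs to annuli are null by Lemma~\ref{lem:4}(a). So Lemma~\ref{lem:3} gives, for $\phi\in C_0^\infty(\mathbb R)$,
\begin{equation}\label{green}
\int\phi\bigl[(G,Y')-(Y,G')\bigr]dt=\int\dot\phi\bigl[(\dot Y,Y')-(Y,\dot Y')\bigr]dt .
\end{equation}
Let $\phi=1$ for $t\geq-T$ on the supports and $\phi=0$ for $t\leq-T-1$. As $T\to\infty$ the right side tends to zero, and P4 follows.
\end{proof}

One consequence of this proof is used in both of the following sections.

\begin{lemma}\label{lem:7}
Under the assumptions of Theorem~\ref{th:1}(b) let $u$ be null, let $v$ be as in (\ref{dec}), and let $d_a\geq2$. If $-\Delta v^{(a)}=(\sH v)^{(a)}$ holds in distributions on $X_a\setminus0$, then it holds on $X_a$, so that $v^{(a)}\in H^2(X_a)$.
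\end{lemma}

\begin{proof}
By assumption (\ref{green}) holds when $Y'$ represents a test function in $C_0^\infty(X_a)$. For $d_a\geq2$ such $Y'$ is bounded and $\dot Y'\in L^2$. Now let $T\to\infty$ as before.
\end{proof}

\section{The Case of Dimensions $d=2$ and $d\geq4$}\label{sec:3}

In these dimensions a null vector does not feel the interactions. The geometric requirement is
\begin{itemize}
\item[R4] None of the differences $d_a-d_b$ with $a\leq b$ equals $1$ or $3$.
\end{itemize}
It is satisfied by (\ref{ham}) for all $N$ if $d=2$ or $d\geq4$.

\begin{theorem}\label{th:2}
If $H$ satisfies R1--2 and R4, then every eigenvalue of $H$ has finite multiplicity.
\end{theorem}

\begin{proof}
We show by induction on $\dim X$ that $H$ is tame, and that every null $u$ satisfies $-\Delta u^{(a)}=(\sH u)^{(a)}$ in distributions on the whole of each $X_a$. For $X=\{0\}$ there is nothing to prove. Assume both claims for the proper subsystems. By the last assertion of Lemma~\ref{lem:3}, the second claim then holds for null outer vectors of $H$.

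In particular, for $\Phi\in E_\sigma$ each component of $e^{-\sigma t}\Phi$ is harmonic on $X_a\setminus0$. It is homogeneous of degree $1-d_a/2-\sigma$. So it vanishes unless $\sigma=d_a/2-1+l$ with an integer $l\geq0$. By R4 no such $\sigma$ lies in $(0,1)$. Lemma~\ref{lem:6} now gives $\cZ=\cW$. Thus R3 holds, and $H$ is tame by Theorem~\ref{th:1}.

A null $u$ has $\mu=0$, so its radial cutoffs to annuli are null, and the equation holds on $X_a\setminus0$. There are no $p_j$ in (\ref{dec}), and Lemma~\ref{lem:7} extends the equation across the origin. This completes the induction. Since $\tau$ was arbitrary, the theorem follows from P1.
\end{proof}

\section{The Case of Three Dimensions}\label{sec:4}

For $d=3$ virtual levels do occur, and R3 has to be verified. We replace R4 by
\begin{itemize}
\item[R5] All $d_a$ are multiples of $3$, and $V_a(y)=O(|y|^{-2-\epsilon})$ for some $\epsilon\in(0,1)$.
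\end{itemize}

\begin{theorem}\label{th:3}
Let $H$ satisfy R1 and R5, and suppose that no proper subsystem with $\dim X^a\geq9$ has a virtual level at $\tau$. Then $\dim\ker(H-\tau)<\infty$. In particular, for $N\leq4$ particles in $\mathbb R^3$ every eigenvalue has finite multiplicity.
\end{theorem}

We postpone the proof until the subsystems with $\dim X^a=3$ and $6$ have been shown to be tame. Below $u^{(0)}$ is the component with index $a_{\min}$, which is present only if $\tau=0$.

\begin{lemma}\label{lem:8}
Let $\dim X=3$. Then $H$ is tame, and $\|\psi\|_R+R\|\nabla\psi\|_R=O(R^{-1/4})$ for $\psi\in\cW$. For $\tau=0$ put $j=1$ if there is a virtual level and $j=0$ otherwise. Then $L\varphi=0$ has a solution with
\[
\varphi=|x|^{-j}+O(|x|^{-j-\epsilon}),\qquad\nabla(\varphi-|x|^{-j})=O(|x|^{-j-1-\epsilon}).
\]
Every null $u$ has the form $u^{(0)}=\alpha\phi/|x|+v$ with $v\in H^2(\mathbb R^3)$. Here $\alpha=0$ if $j=0$, and $v(0)=0$ if $j=1$.
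\end{lemma}

\begin{proof}
If $\tau\neq0$, then $\cS=0$, and by Lemma~\ref{lem:6} all $w\in\cZ$ have infinite order. Let $\tau=0$. The operator $T=(-\Delta)^{-1}V$ is compact on the continuous functions vanishing at infinity, and $\cZ=\ker(1+T)$. Iterating $w=-Tw$ gives $w=c/|x|+O(|x|^{-1-\epsilon})$ with $4\pi c=-\int Vw$, and the corresponding bound for the gradient. The critical numbers are half--integers. So if $c=0$, the order of $w$ is at least $3/2$ by Lemma~\ref{lem:6}. This proves R3 and the bound on $\psi$. The bound on $\nabla\psi$ follows from (\ref{good}).

If $j=1$, take $\varphi=w/c$ for some $w$ with $c\neq0$. If $j=0$, the cokernel of $1+T$ consists of the functions $Vw$ with $w\in\cZ$, and $\int Vw\,T1=-\int Vw=0$. By the Fredholm alternative $(1+T)(\varphi-1)=-T1$ has a solution, which has the stated decay.

The form of $u^{(0)}$ follows from (\ref{dec}) and Lemma~\ref{lem:7}. If $j=1$, then $\phi/|x|\in\cD$, and the symmetry of $\sH$ on the pair $v$, $\phi/|x|$ gives $v(0)=0$.
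\end{proof}

\begin{lemma}\label{lem:9}
If $\dim X=6$, then $H$ is tame.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:8} and Theorem~\ref{th:1} it suffices to check R3. Let $b$ run over the three--dimensional subspaces $X_b$, which meet only at the origin. Put $r=|x^b|$, and let $j=j_b$ and $\varphi_b$ be given by Lemma~\ref{lem:8} for $H^b$. Throughout $0<\sigma<1$.

\emph{Step 1: the spaces $E_\sigma$.} Let $u=e^{-\sigma t}\Phi$ with $\Phi\in E_\sigma$. The component $u^{(b)}$ is harmonic on $X_b\setminus0$. So it vanishes unless $\sigma=1/2$, and in that case it equals $\beta_b/|x_b|$ with a constant vector $\beta_b$. The component $u^{(0)}$ is harmonic off the $X_b$.

Near a point of $X_b\setminus0$ apply Lemma~\ref{lem:8} to the Fourier coefficients from Lemma~\ref{lem:3}. If $j=0$, we find that $u^{(0)}$ is harmonic across $X_b$. If $j=1$, let $\bar u$ be the mean of $u^{(0)}$ over the spheres $|x^b|=r$. Then $u^{(0)}-\bar u$ is harmonic across $X_b$ and vanishes on $X_b$. The condition $v(0)=0$ says that $\partial_r(r\bar u)=0$ at $r=0$. So the even extension of $r\bar u$ is harmonic in the four variables $(r,x_b)$.

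By interior estimates for harmonic functions, the union of the unit spheres of all $E_\sigma$ with $0<\sigma<1$ is precompact in $\cS$. In view of Lemma~\ref{lem:4}(c), only finitely many of these spaces are non-zero, and each has finite dimension. By Lemma~\ref{lem:6}, $\cZ=\cZ_\sigma$ for small $\sigma$, so $\dim\cZ<\infty$.

\emph{Step 2: approximate growing solutions.} For $\Psi\in E_\sigma$ consider the Kelvin transform $p=e^{\sigma t}\Psi$ of $e^{-\sigma t}\Psi$. Its component $p^{(0)}$ is harmonic off the $X_b$ and homogeneous of degree $\sigma-2$. By Step 1, in a cone around $X_b$,
\[
p^{(0)}=\xi_b(x_b)r^{-j}+O(r|x|^{\sigma-3}),
\]
where $\xi_b$ is smooth and homogeneous, and the gradient of the remainder is $O(|x|^{\sigma-3})$. The component $p^{(b)}$ is a constant vector, which is zero unless $\sigma=1/2$. It corresponds to a function $\psi_b\in\cW^b\subset L^2(X^b)$.

Let $\zeta_b=\zeta(r/|x_b|^{1-\eta})$, where $\zeta$ is a smooth cutoff with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. For large $|x|$ put
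\[
z=\Bigl(1-\sum_b\zeta_b\Bigr)p^{(0)}+\sum_b\zeta_b\bigl[\xi_b(x_b)\varphi_b(x^b)+\psi_b(x^b)\bigr],
\]
and cut $z$ off smoothly in a fixed ball. (If $\tau\neq0$, only the terms with $\psi_b$ are present.) With $\ell=R^{1-\eta}$ the contributions to $R^{1-\sigma}\|Lz\|_R$ are, up to constants:
\begin{itemize}
\item $(R/\ell)^2\ell^{-\epsilon}$ from the potentials acting on the first term;
\item $(\ell/R)^{1/2}$ from $\Delta_b\xi_b$ and from the potentials other than $V_b$ acting on $\zeta_b\xi_b\varphi_b$;
\item $(\ell/R)^{1/2}+(R/\ell)^{3/2}\ell^{-\epsilon}$ from $[\Delta,\zeta_b](\xi_b\varphi_b-p^{(0)})$;
\item $R^{-\epsilon}+(R/\ell)^2\ell^{-1/4}$ from $\zeta_b\psi_b$.
\end{itemize}
Thus for small $\eta>0$ there is $\gamma>0$ with
\begin{equation}\label{approx}
\|Lz\|_R=O(R^{\sigma-1-2\gamma}).
\end{equation}
Also, $R^{-1-\sigma}S_Rz$ converges to $p$ on annuli, and its derivatives $\nabla_b$ stay bounded in $L^2$ near $X_b\setminus0$.

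\emph{Step 3: Wronskians.} Let $\chi=\phi(g_\delta)$ be a cutoff equal to one near the origin, and put
\[
B(\Psi,\Phi)=\langle[-\Delta,\chi]e^{\sigma t}\Psi,e^{-\sigma t}\Phi\rangle,\qquad\Psi,\Phi\in E_\sigma .
\]
Near $X_b$ we have $|\nabla g_\delta\cdot\nabla p^{(0)}|\leq C|x||\nabla_bp^{(0)}|+Cr|\nabla^bp^{(0)}|$, which is locally square integrable. So as $\delta\to0$ the form $B$ tends to its value for a radial cutoff, namely $2\sigma(\Psi,\Phi)$. Fix $\delta$ for which $B$ is non-degenerate.

Let $w\in\cZ$ have order $\sigma$, and put $\chi_R=\chi(\cdot/R)$. Since $Lw=0$,
\[
\omega_R(\Psi):=\langle[L,\chi_R]z,w\rangle=-\langle\chi_RLz,w\rangle .
\]
By (\ref{approx}), $\omega_R=\omega_\infty+O(R^{-\gamma})$ for some functional $\omega_\infty$ on $E_\sigma$. On the other hand, if $c_nR_n^{\sigma-1}S_nw\to e^{-\sigma t}\Phi$ on annuli, then $c_n\omega_{R_n}\to B(\cdot,\Phi)$ by Step 2.

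Apply this to the scales from Lemma~\ref{lem:6}. We get $\omega_{R_n}/m(R_n)\to B(\cdot,\Phi)\neq0$. This excludes $m(R_n)\to\infty$, so $m$ is bounded. Since $m(R_n)\geq R_n^{-o(1)}$, it also excludes $\omega_\infty=0$.

As $m$ is bounded, $R_n^{\sigma-1}S_nw$ is a blow--down sequence for arbitrary scales. By Lemma~\ref{lem:4}(b) each of its limit points is $e^{-\sigma t}\Phi$ with $\Phi\in E_\sigma$. The equation $B(\cdot,\Phi)=\omega_\infty$ determines $\Phi$ and shows that $\Phi\neq0$. Hence $R^{\sigma-1}S_Rw$ converges as $R\to\infty$.

The limit depends linearly on $w$ among the solutions of order $\geq\sigma$, and it vanishes exactly for those of higher order. A basis of $\cZ$ modulo $\cW$ that respects the filtration by order therefore satisfies R3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3}]
The subsystems with $\dim X^a\leq6$ are tame by Lemmas~\ref{lem:8} and \ref{lem:9}. For the larger proper subsystems R3 holds by assumption, so they are tame by Theorem~\ref{th:1}(b) and induction on $\dim X^a$. Now Theorem~\ref{th:1}(a) applies to $H$. For $N\leq4$ all proper subsystems have $\dim X^a\leq6$, and the assumption is void at every $\tau$.
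\end{proof}

\begin{remark}
The proof also allows virtual levels in the larger subsystems, provided they satisfy R3. We do not know how to remove this condition for $N\geq5$. It is what makes the scaling limits along different sequences of scales compatible, and hence the set of critical numbers countable.
\end{remark}

\end{document}
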